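\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\newtheorem{theoreme}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\nn}{\mathsf n}
\newcommand{\mm}{\mathbf m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\Rap}{\operatorname{RapDec}}
\newcommand{\spn}{\operatorname{span}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Critical estimates for Fourier integral operators]{Critical square function and local smoothing estimates for Fourier integral operators with definite cinematic curvature}
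\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$ we determine which Fourier integral operators with definite cinematic curvature satisfy the square function inequality at $p=2n/(n-1)$, and which satisfy local smoothing in the whole Euclidean range. In both cases the answer is a condition on the Jacobi fields along bicharacteristics. It is satisfied by all curved convex cones. It is satisfied by the half-wave equation of a Finsler metric exactly when the metric has scalar flag curvature. The proof combines a twistor construction, an $L^n$ estimate for a degenerate Monge--Amp\`ere equation, and the positive current from OpenAI's proof of the Euclidean local smoothing conjecture.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the class of Fourier integral operators $\mathscr F\in I^{\sigma-1/4}(Z,Y;\mathscr C)$ with cinematic curvature, whose model is $e^{it\sqrt{-\Delta}}$. Here $\dim Z=n+1$ and $\dim Y=n$. We assume that the projections of the canonical relation $\mathscr C$ to $T^*Y\setminus0$ and to $Z$ are submersions, and that the cone which $\mathscr C$ determines in each $T^*_zZ$ has $n-1$ nonzero principal curvatures of the same sign. Put
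\[
p_n=\frac{2n}{n-1},\qquad \sigma(p)=\max\Big\{0,\frac{n-1}2-\frac np\Big\}.
\]
Sogge's local smoothing conjecture \cite{Sogge} says that the model operator loses only $\sigma(p)+\e$ derivatives in space-time $L^p$.

When $n=2$, variable coefficients make no difference. Mockenhaupt, Seeger and Sogge \cite{MSS} reduced local smoothing to a square function inequality. Gao, Miao and Yang \cite{GMY} proved that inequality at $p=3$, and Gao, Liu, Miao and Xi \cite{GLMX} reached $p=4$ by extending the theorem of Guth, Wang and Zhang \cite{GWZ}. When $n\ge3$, Kakeya compression destroys the Euclidean range for some operators \cite{Bou,MS}. The estimates of \cite{BHS,GHLW,W1}, which hold for the whole class, therefore begin above $p_n$. For the round cone, OpenAI \cite{OAI} recently proved the conjecture in all dimensions, and Temur \cite{Tem} deduced the square function inequality from their argument. That argument uses the quadratic equation of the cone and translation invariance. We determine the exact class of operators for which its two conclusions remain true.

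The fibres of $\mathscr C\to T^*Y$ project to curves in $Z$, the \emph{rays}. Locally, rays are parametrized by the points $\ell$ of the contact manifold $S^*Y$. The rays through a point $z$ form a Legendrian submanifold. Its tangent space at $\ell$ is a Lagrangian subspace $\Lambda(z,\ell)$ of the contact hyperplane at $\ell$. As $z$ moves along the ray, $\Lambda(z,\ell)$ traces the \emph{Jacobi curve} of $\ell$; compare \cite{AZ}. The tangent space to the fibre of $S^*Y\to Y$ is another Lagrangian subspace $\Lambda_Y$. By a \emph{circle} we mean a family
\[
\spn\{E_j^0+rE_j^1:1\le j\le n-1\},\qquad r\in\R\cup\{\infty\},
\]
where the vectors $E^0_j,E^1_j$ form a basis of the contact hyperplane. A circle is determined by any three of its points, and $r$ is determined up to a M\"obius transformation. Consider the conditions
\begin{itemize}
\item[$(\mathbf A)$] every Jacobi curve lies in a circle;
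\item[$(\mathbf B)$] every Jacobi curve lies in a circle that passes through $\Lambda_Y$.
\end{itemize}
Section \ref{s6} expresses them in terms of the phase function.

\begin{theoreme}\label{T1}
Let $n\ge3$ and let $\mathscr C$ be as above. The following are equivalent.
\begin{enumerate}
\item $\mathscr C$ satisfies $(\mathbf B)$.
\item Every $\mathscr F\in I^{\sigma-1/4}(Z,Y;\mathscr C)$ with $\sigma<0$ maps $L^{p_n}_{\rm comp}(Y)$ to $L^{p_n}_{\rm loc}(Z)$.
\item For $2\le p<\infty$, every $\mathscr F\in I^{\sigma-1/4}(Z,Y;\mathscr C)$ with $\sigma<-\sigma(p)$ maps $L^{p}_{\rm comp}(Y)$ to $L^{p}_{\rm loc}(Z)$.
\end{enumerate}
\end{theoreme}

\begin{remark}
Our second main result, Theorem \ref{T2} below, says that the square function inequality holds at $p_n$ if and only if $(\mathbf A)$ holds. For $n=2$ both conditions are automatic, in agreement with \cite{GLMX}. Condition $(\mathbf B)$ is the conic form of Bourgain's condition for H\"ormander's oscillatory integrals \cite{Bou,GuoWZ}. Condition $(\mathbf A)$ is the vanishing of a Weyl-type curvature \cite{Mak}, and it does not force the cones to be quadrics. We make no claim about indefinite cones or about $\sigma=-\sigma(p)$.
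\end{remark}

We record two consequences.

\begin{corollary}\label{C1}
Let $q\in C^\infty(\R^n\setminus0)$ be real and homogeneous of degree one, with semidefinite Hessian of rank $n-1$. Then
\[
\|e^{itq(D)}f\|_{L^p(\R^n\times[1,2])}\lesssim\|f\|_{L^p_\alpha},\qquad 2\le p<\infty,\quad\alpha>\sigma(p),
\]
and the square function inequality \eqref{SF} holds for the phase $x\cdot\xi+tq(\xi)$.
\end{corollary}

\begin{corollary}\label{C2}
Let $Y$ be a closed connected Finsler manifold of dimension $n\ge3$, and let $Q$ be a classical pseudodifferential operator whose principal symbol is the dual norm. The estimates
\[
\|e^{-itQ}f\|_{L^p(Y\times[0,1])}\lesssim\|f\|_{L^p_\alpha(Y)},\qquad 2\le p<\infty,\quad\alpha>\sigma(p),
\]
all hold if and only if the metric has scalar flag curvature. For a Riemannian metric this means constant sectional curvature.
\end{corollary}

Every projectively flat Finsler metric has scalar flag curvature \cite{BCS}. The link between Bourgain's condition and constant sectional curvature was found in \cite{DGGZ}.

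Three ideas come from \cite{OAI}, for which we follow the account in \cite{W2}: the quaternionic Hessian on an enlarged space, the flat identity in Lemma \ref{current}, and the scalar comparison in an auxiliary radius. The use of angular orthogonality at the largest radius is Temur's \cite{Tem}. We prove everything we need from these papers. The new ingredients are the construction of the enlarged space for curved rays and non-quadratic cones, and a majorant theorem which separates the nonlinear equation from the wave. Because of this separation, the current only has to be conserved approximately.

Section \ref{s2} reduces the positive results to a perturbation of the flat equation. Section \ref{s3} builds the enlarged space, and Section \ref{s4} proves the majorant theorem. Section \ref{s5} completes the positive results. Section \ref{s6} shows that the conditions are necessary.

\subsection*{Notations}
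We put $m=n-1$ and $x=(x',x_n)$. The dot product is complex bilinear. Implicit constants may depend on $\e$ and on the operator, but a constant $C$ in an exponent depends only on $n$. A term is \emph{negligible}, written $\Rap(\lambda)$, if it is $O(\lambda^{-L})$ for every $L$. We use the same word for $O(h^\infty)$.

\section{Preliminaries and Reductions}\label{s2}

Let $\Omega_0\subset\R^{n+1}$ be a ball and $\Gamma_0\subset\R^n$ an open cone. Let $\phi(z,\xi)$, $z=(t,x)$, be smooth on $\Omega_0\times\Gamma_0$ and homogeneous of degree one. In suitable local coordinates our hypotheses become
\begin{itemize}
\item[$\mathbf H_1$] $\xi\mapsto\p_x\phi(z,\xi)$ is a diffeomorphism onto its image;
\item[$\mathbf H_2$] the function $q$ defined by $\p_t\phi+q(t,x,\p_x\phi)=0$ has semidefinite $\xi$-Hessian of rank $m$.
\end{itemize}
Put $\mathscr Tf(z)=\int e^{i\phi(z,\xi)}\widehat f(\xi)\,d\xi$. Let $\{\chi_\nu\}$ be a standard smooth partition of unity into sectors of aperture $\lambda^{-1/2}$, and put $f_\nu=\chi_\nu(D)f$.

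\begin{theoreme}\label{T2}
Let $n\ge3$. The phase $\phi$ satisfies $(\mathbf A)$ if and only if the following holds. For all open sets $\Omega\Subset\Omega'\Subset\Omega_0$, every closed subcone of $\Gamma_0$ and every $\e>0$,
\begin{equation}\label{SF}
\|\mathscr Tf\|_{L^{p_n}(\Omega)}\lesssim\lambda^\e\Big\|\Big(\sum_\nu|\mathscr Tf_\nu|^2\Big)^{1/2}\Big\|_{L^{p_n}(\Omega')}+\Rap(\lambda)\|f\|_2
\end{equation}
whenever $\widehat f$ is supported in the subcone and in $\lambda/2\le|\xi|\le2\lambda$.
\end{theoreme}

\subsection{A pencil of vector fields}
Assume $(\mathbf A)$ and work near one ray. By taking three points on each Jacobi curve, we can choose the vectors $E_j^0,E_j^1$ to be smooth vector fields on the space of rays. By $\mathbf H_2$ the parameter $r$ is a coordinate along each ray wherever it is finite. So $(r,\ell)$ are coordinates on the space of pairs $(z,\ell)$ with $z\in\ell$. The fibres of $(z,\ell)\mapsto z$ are tangent to vector fields
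\[
E_j=E_j^0+rE_j^1+c_j(r,\ell)\p_r .
\]

\begin{lemma}\label{pencil}
Each $c_j$ is a polynomial in $r$ of degree at most three. The $E_j$, extended polynomially, span an involutive distribution for all $r\in\R$. If the $E^0_j$ span an involutive distribution, then $c_j(0,\ell)=0$.
\end{lemma}

\begin{proof}
Let $\theta$ be a contact form, and let $e^k_0,e^k_1$ be one-forms dual to $E^0_k,E^1_k$. The distribution is the common kernel of $\theta$, the forms $e_1^k-re_0^k$, and $dr-\sum c_ke^k_0$. The $\ell$-component of $[E_j,E_k]$ is
\[
[E_j^0+rE_j^1,E_k^0+rE_k^1]+c_jE_k^1-c_kE_j^1 .
\]
Since $m\ge2$ we can take $k\neq j$. Applying $e_1^k-re_0^k$ gives
\[
c_j=-(e_1^k-re_0^k)\big([E_j^0+rE_j^1,E_k^0+rE_k^1]\big).
\]
This proves the first and last assertions. Involutivity is now a polynomial identity in $r$ which holds on an interval.
\end{proof}

\subsection{Reduction to propagators}
Let $Q(t)$ be a smooth family of classical first order pseudodifferential operators on $\R^n$, with compactly supported kernels and real principal symbol $q$. Let $\mathscr S(t,t_0)$ be the propagator of $D_t+Q(t)$.

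\begin{proposition}\label{prop}
Let $\ell_0$ be a bicharacteristic over a compact interval $I$. Suppose that $\mathbf H_2$ and $(\mathbf A)$ hold in a conic neighbourhood of $\ell_0$, and that the Jacobi curve of $\ell_0$ omits a point of its circle. Let $t_0\in I$. Let $P$ be an operator of order zero whose symbol is supported in $|\xi|\approx\lambda$ and in a sufficiently small conic neighbourhood of $\ell_0(t_0)$. Let $\{g_\nu\}$ be either the single function $f$, or the family $\chi\,\mathscr Tf_\nu(t_0,\cdot)$ with $\chi\in C_c^\infty$. Then, uniformly in $t_0$,
\[
\Big\|\mathscr S(\cdot,t_0)P\sum_\nu g_\nu\Big\|_{L^{p_n}(I\times\R^n)}\lesssim\lambda^\e\Big\|\Big(\sum_\nu|g_\nu|^2\Big)^{1/2}\Big\|_{L^{p_n}(\R^n)}+\Rap(\lambda)\|f\|_2 .
\]
\end{proposition}

\begin{proof}[Proof that $(\mathbf A)$ implies \eqref{SF}]
By compactness we may assume that $\Omega=I\times B$, that $\chi=1$ on $2B$, that $I\times\operatorname{supp}\chi\subset\Omega'$, and that $I$ is much shorter than the radius of $B$. For each $t$ the operator $\mathscr T$ is elliptic, so $\mathscr Tf$ solves microlocally an equation $(D_t+Q(t))u=0$. By propagation of singularities, $\mathscr Tf=\mathscr S(\cdot,t_0)\chi\mathscr Tf(t_0)$ on $\Omega$ up to a negligible error. Apply the proposition with finitely many operators $P$, and integrate the $p_n$-th power over $t_0\in I$.
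\end{proof}

\begin{proof}[Proof that $(1)$ implies $(2)$ and $(3)$ in Theorem \ref{T1}]
Microlocalize near a pair $(z_0,\ell_0)$. Choose the frames so that $\spn E^0=\Lambda_Y$ and $r(z_0,\ell_0)$ is finite. Let $I$ contain $0$ and $r(z_0,\ell_0)$ in its interior.

Take an $n$-dimensional submanifold $M_0\ni\ell_0$ of $S^*Y$ whose tangent space at $\ell_0$ meets the contact hyperplane in $\spn E^1$. Then $\R\times M_0$ is transverse to the $E_j$. By Lemma \ref{pencil}, near $I\times\{\ell_0\}$ there are first integrals $(t,x)$ of the $E_j$ such that, on $\R\times M_0$, we have $t=r$ and $x$ is the base point in $Y$. They are coordinates on $Z$ near $z_0$. On $\{r=0\}$ we have $t=0$, and $x$ is again the base point.

The canonical one-form of $T^*Y$ annihilates the $E_j$, so it equals $\xi\cdot dx-q\,dt$. For fixed $t$ the map to $(x,\xi)$ is canonical, and hence $q=q(t,x,\xi)$. The bicharacteristics of $D_t+q(t,x,D)$ are the curves $\ell=\text{const}$, and their Jacobi curves are arcs of the given circles. Thus Proposition \ref{prop} applies with $t_0=0$.

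By construction $\mathscr F$ and $\mathscr S(\cdot,0)$ have the same canonical relation near $(z_0,\ell_0)$. Modulo smoothing operators, $\mathscr Ff(t,\cdot)=B(t)\mathscr S(t,0)f$ with $B(t)$ pseudodifferential of order $\sigma$. Summing over dyadic $\lambda$ gives (2). Interpolating the dyadic estimate with the $L^2$ bound and the fixed time bounds of \cite{SSS} gives (3).
\end{proof}

\subsection{Normalization and parabolic rescaling}
It suffices to prove Proposition \ref{prop} with $I$ replaced on the left by $\{t\in I:|t-t_0|\ge c\}$, for each fixed $c>0$. Indeed, this gives the required $L^{p_n}(\R^n)$ bound at some time $t_1$ with $|t_1-t_0|\ge2c$. A second application, to a single function at time $t_1$, covers the remaining times.

Put $\delta=\lambda^{-\e}$ and $h=(\lambda\delta^2)^{-1}$. Split $P$ into $O(\delta^{-C})$ pieces, each localized within $\delta^2$ of a position and a direction. Their kernels are bounded by $\delta^{-C}\lambda^n(1+\lambda|x-y|)^{-n-1}$. It is therefore enough to treat one piece. Let $\ell_*$ be its central ray. All choices below can be made locally smoothly in $(\ell_*,t_0)$, so all bounds are uniform.

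Choose the frames so that $r=0$ at time $t_0$ and $r$ is finite near $I$. The matrix $d\theta(E_j^0,E_k^1)$ is symmetric and definite. After a constant change of frame, and possibly of the sign of $r$, there are Darboux coordinates $\ell=(y,\eta)\in\R^n\times\R^m$ centred at $\ell_*$ with
\[
\theta=dy_n+\eta\cdot dy',\qquad E_j^0(0)=\p_{\eta_j},\qquad E_j^1(0)=-\p_{y_j}.
\]
Reparametrize time so that $r=t$ on $\ell_*$. The rays with $\eta=0$ foliate a neighbourhood of $\ell_*$ in space-time, and we use their label $y$ as the new space coordinate $x$.

Write $\om=\xi'/\xi_n$. For fixed $t$, the map $(x,\om)\mapsto\ell$ is a contact map taking $(x,0)$ to $(x,0)$. Its differential at the origin maps the span of the $\p_{\om_j}$ to that of the $\p_{\eta_j}-t\p_{y_j}$. Since it preserves $d\theta$ on the contact hyperplane, it maps $\p_{\om_j}$ to $\p_{\eta_j}-t\p_{y_j}$.

Now replace $(x',x_n,\om)$ by $(\delta x',\delta^2x_n,\delta\om)$, do the same with $(y,\eta)$, and multiply $E_j$ by $\delta$. By Taylor's formula all objects extend smoothly to $\delta=0$. They are defined for $t$ in an open interval $I_0\supset I$ and, when $\delta$ is small, on any prescribed bounded set of $(x,\om)$. They have the following properties.
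\begin{itemize}
\item[$\mathbf M_1$] At $\delta=0$ we have $r=t$, $\eta=\om$ and $y=(x'-t\om,x_n+t|\om|^2/2)$. For all $\delta$ we have $r=0$ when $t=0$, and $\ell=(x,0)$ when $\om=0$.
\item[$\mathbf M_2$] The $E_j$ span the same distribution as the $\p_{\om_j}$. Their Taylor coefficients in $\delta$ are polynomial in $(r,\ell)$, and at $\delta=0$ they equal $\p_{\eta_j}-r(\p_{y_j}-\eta_j\p_{y_n})$.
\item[$\mathbf M_3$] $\theta$ is a nonzero multiple of $dx_n+\om\cdot dx'-H\,dt$, where $H(t,x,\om)=|\om|^2/2+O(\delta)$ in $C^\infty$. The rays are the integral curves of
\[
T=\p_t+H_\om\cdot\p_{x'}+(H-\om\cdot H_\om)\p_{x_n}-(H_{x'}-\om H_{x_n})\cdot\p_\om .
\]
\end{itemize}

Up to negligible errors, the rescaled solutions $u_\nu$ satisfy
\begin{equation}\label{eq}
D_tu+h^{-1}q(t,x,hD)u+q_0(t,x,hD)u=0,\qquad q=\xi_nH(t,x,\xi'/\xi_n),
\end{equation}
where $q_0$ is bounded with all its derivatives. By Egorov's theorem they are microlocalized to a fixed compact subset of $\{\xi_n>0\}$, and the symbols may be cut off away from that set. We may assume that their semiclassical Fourier transforms are supported in a fixed compact subset of $\{\xi_n>0\}$. We normalize so that $\|u_\nu(t)\|_2\le1$.

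For $W\in\C^m$ and $s>0$ put
\begin{equation}\label{F0}
F_0[u]=\exp\Big(-\frac{s\xi_n}{2h}\Big|W-\frac{\xi'}{\xi_n}\Big|^2\Big)(hD)\,u(t,x).
\end{equation}
Fix $s\approx1$, $t=0$, $x$, and a real $W$. In the original coordinates, $F_0[u_\nu]$ is the pairing of $g_\nu$ with a packet of frequency $\approx\lambda$, concentrated within $\lambda^{-1/2+\e}$ of one point and one direction. Integration by parts in $x$ and $\mathbf H_1$ show that
\begin{equation}\label{overlap}
F_0[u_\nu]\ \text{is negligible for all but $h^{-C\e}$ indices $\nu$.}
\end{equation}
Proposition \ref{prop} is thus reduced to the following statement.

\begin{proposition}\label{model}
For every compact $I'\subset I_0\setminus\{0\}$ and every $L$,
\[
\Big\|\sum_\nu u_\nu\Big\|_{L^{p_n}(I'\times\R^n)}\lesssim h^{-C\e}\Big\|\Big(\sum_\nu|u_\nu(0)|^2\Big)^{1/2}\Big\|_{L^{p_n}(\R^n)}+h^L .
\]
\end{proposition}

\section{Commuting vector fields via a space of loops}\label{s3}

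The enlarged space will consist of rational curves which are close to double covers of complexified rays. The construction is in the spirit of Penrose \cite{Pen}; related structures appear in \cite{Bie}.

Fix $N=N(\e)$ with $\delta^{N-1}\le h$. We write $f\equiv g$ if $f-g$ vanishes to order $N$ at $\delta=0$. Let $\A=\R[\delta]/(\delta^N)$, and identify polynomials over $\A$ with their representatives of degree less than $N$ in $\delta$. Since $\delta$ is nilpotent, a polynomial map or matrix over $\A$ is invertible if it is so at $\delta=0$. For $X=(X_0,X',X_n)$ put
\[
\nn(W)=\Big(1,W,-\frac{W\cdot W}2\Big),\qquad G^\flat(X)=\Big(\frac1{X_0},\frac{X'}{X_0},X_n+\frac{X'\cdot X'}{2X_0}\Big).
\]

\subsection{First integrals}
\begin{lemma}\label{formal}
After a change of the parameter $r$ which is trivial at $\delta=0$, there are maps $\gamma,\xi$ with entries in $\A[r,\ell]$, $v$ with entries in $\A[\ell]$, $\tilde\xi$ with entries in $\A[r^{-1},\ell]$, and $\Gamma$ with entries in $\A[X_0^{-1},X]$, such that:
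\begin{enumerate}
\item at $\delta=0$ we have $\gamma=(0,y)+r\nn(\eta)$, $v=\eta$ and $\Gamma=\mathrm{id}$;
\item $\gamma(r,\ell)\equiv\Xi(t,x)$ for a smooth map $\Xi=(t(1+O(\delta)),x)$;
\item $\Gamma(\gamma)-r\nn(v)$ has entries in $\A[r^{-1},\ell]$;
\item $\theta=\xi\cdot d\gamma=\tilde\xi\cdot d(G^\flat\circ\Gamma\circ\gamma)$ over $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma^\flat=(0,y)+r\nn(\eta)$. Then $\A[r,\ell]=\A[\gamma^\flat,\eta]$, and in these coordinates $E_j=\p_{\eta_j}$ at $\delta=0$. Take linear combinations of the $E_j$ whose $\eta$-components are exactly $\p_{\eta_j}$. By involutivity they commute. The Poincar\'e lemma, applied order by order in $\delta$, gives polynomial first integrals $\gamma$ equal to $(r,y)$ on $\eta=0$. Assertion (2) follows from $\mathbf M_1$ and $\mathbf M_2$, with $\Xi=(r(t,x,0),x)$.

Because $c_j$ is cubic, $r^{-1}E_j$ is a derivation of $\A[r^{-1},\ell]$. We have
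\[
G^\flat(\gamma^\flat)=\big(r^{-1},\ \eta+r^{-1}y',\ y_n+y'\cdot\eta+|y'|^2/2r\big).
\]
So $\A[r^{-1},\ell]=\A[G^\flat(\gamma^\flat),y']$, and in these coordinates $r^{-1}E_j=-\p_{y_j}$ at $\delta=0$. The same argument gives first integrals $G=(g_0,g',g_n)$ with entries in $\A[r^{-1},\ell]$ which reduce to $G^\flat(\gamma^\flat)$.

In the ring $\A[r^{\pm1},\ell]=\A[\gamma_0^{-1},\gamma,\eta]$ a first integral does not depend on $\eta$. Hence the formula
\[
\Gamma(\gamma)=\big(1/g_0,\ g'/g_0,\ g_n-g'\cdot g'/2g_0\big)
\]
defines $\Gamma$, and $G=G^\flat\circ\Gamma\circ\gamma$. Both $d\gamma$ and $dG$ span the annihilator of the $E_j$, each over its own ring. This gives (4).

Finally, as a polynomial in $r^{-1}$, $g_0$ has a root $b\in\delta\A[\ell]$, and its derivative $a$ there is $1$ at $\delta=0$. Replace $r$ by $r/(a(1-br))$. This preserves both rings and gives $g_0\in r^{-1}+\delta r^{-2}\A[r^{-1},\ell]$. Then (3) holds, with $v$ the value of $g'$ at $r=\infty$.
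\end{proof}

\subsection{Loops}
Let $X\in\R^{n+1}$, $\tau\in\C\setminus0$ and $W\in\C^m$. Put $s=|\tau|$ and $w=(w_0,\dots,w_m)=(\log\tau,W)$. For a large constant $C_0$ let $\cD$ be the box
\[
|X_i|,\ |\Re W_j|,\ |\Im W_j|\le C_0,\qquad\log h\le\Re w_0\le C_0,
\]
with $\Im w_0$ taken modulo $2\pi$. We work on its unit neighbourhood.

For $u(\mu)=\sum_{k\ge1}u_k\mu^k$ with $u_k\in\C^{n+1}$, put $u^*(\mu)=\sum\bar u_k\mu^k$ and
\[
\mathbf X(\zeta)=X+u(\mu)+u^*(-s^2/\mu),\qquad\mu=\tau/\zeta .
\]
Then $\mathbf X(-1/\bar\zeta)=\overline{\mathbf X(\zeta)}$. Fix $R$ large in terms of $C_0$, and let $\Pi_+$ be the projection to positive powers of $\mu$ on $|\mu|=R$. We determine $u$ by
\begin{equation}\label{loop}
\Pi_+\Gamma(\mathbf X)=\tfrac12\mu\,\nn(W),\qquad\text{that is,}\qquad u=\tfrac12\mu\,\nn(W)-\Pi_+(\Gamma-\mathrm{id})(\mathbf X).
\end{equation}
Use the Wiener algebra of the circle $|\mu|=R$. On the unit ball about $\mu\nn(W)/2$, the component $\mathbf X_0$ is invertible, and the last expression is a contraction for small $\delta$. So there is a solution $u=\mu\nn(W)/2+O(\delta)$, smooth in $(\delta,X,W,s^2)$ up to $s=0$.

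By \eqref{loop}, $\Gamma(\mathbf X(\zeta))$ extends from the annulus $R/2<|\mu|<R$ to $|\zeta|<2s/R$, with the single pole $\tau\nn(W)/2\zeta$. By symmetry there is a similar extension to $\zeta=\infty$, with pole $-\zeta\,\overline{\tau\nn(W)}/2$. The $X$-Jacobians of $\mathbf X$ and of these two extensions are holomorphic, and equal $\mathrm{Id}+O(\delta)$ by the maximum principle. The chain rule gives
\[
(\p_X\mathbf X)^{-1}\p_{w_k}\mathbf X=\big(\p_X\Gamma(\mathbf X)\big)^{-1}\p_{w_k}\Gamma(\mathbf X).
\]
So this function of $\zeta$ extends to the Riemann sphere with only a simple pole at $0$. It therefore equals $A_k/\zeta+B_k$. Define
\[
a_k=\p_{w_k}-B_k\cdot\p_X,\qquad b_k=A_k\cdot\p_X\qquad(0\le k\le m).
\]
Expanding in powers of $\tau/\zeta$ and $\bar\tau\zeta$ gives
\begin{equation}\label{AB}
A_k=\tfrac12\p_{w_k}(\tau\nn(W))+\delta\tau\,O(1),\qquad B_k=\delta s^2O(1),
\end{equation}
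where the terms $O(1)$ are smooth in $(\delta,X,W,s^2)$.

For fixed $\zeta$, the $2n$ fields $\zeta a_k-b_k$ and $\bar a_k+\zeta\bar b_k$ annihilate $\mathbf X(\zeta)$. Their commutators involve only $\p_X$ and also annihilate $\mathbf X(\zeta)$, so they vanish. Let $e^k,e^{\bar k}$ be generators of an exterior algebra on $\C^{2n}$, and put
\[
d=\sum_k\big(e^k\wedge a_k+e^{\bar k}\wedge\bar b_k\big),\qquad d'=\sum_k\big(e^{\bar k}\wedge\bar a_k-e^k\wedge b_k\big).
\]
From now on $d$ denotes this operator when it acts on functions or forms. Commutativity says that $(d'+\zeta d)^2=0$, and hence
\begin{equation}\label{dd}
d^2=d'^2=dd'+d'd=0 .
\end{equation}
A holomorphic function of $\mathbf X(\zeta)$ is annihilated by $d'+\zeta d$, and so by $dd'$. The same is true of contour integrals of such functions. In particular $dd'X=0$. Clearly $dd'w=0$ as well.

\begin{lemma}\label{weight}
There is a real function $\psi_0\approx(|X_0|+s)^{-1}$ with $dd'\psi_0=0$ and $|d\psi_0|\lesssim\psi_0$.
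\end{lemma}

\begin{proof}
Let $\varrho=(X_0^2+s^2)^{1/2}$. The function $X_0+(\mu-s^2/\mu)/2$ vanishes at $\mu_+=\varrho-X_0$, and its derivative in $\log\mu$ there is $\varrho$. On a circle $|\log(\mu/\mu_+)|=c$, with $c$ small, it has size $\approx\varrho$ and differs from $\mathbf X_0$ by $O(\delta\varrho)$. On this circle the derivatives of $\mathbf X_0(\zeta)$ under $s\p_X,\p_w,\p_{\bar w}$ are $O(\varrho)$. Take
\[
\psi_0=\Re\frac1{2\pi i}\oint\frac{d\mu}{\mu\,\mathbf X_0}=\frac{1+O(\delta)}\varrho .
\]
Locally the contour can be kept fixed in the variable $\zeta$, which gives both assertions about derivatives.
\end{proof}

\subsection{Coordinates adapted to the rays}
Given $(t,x,\om)$, with its parameters $(r,\ell)$, put $\mathbf r(\zeta)=r+(\mu-s^2/\mu)/2$. Let $\langle\cdot\rangle$ denote the constant Laurent coefficient. For $t\in I_0$ introduce coordinates $(t,x,\om,\alpha,\tau)$, with $\alpha\in\R^m$, by
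\[
X=\Xi(t,x)+\langle\gamma(\mathbf r,\ell)\rangle-\gamma(r,\ell)=\Xi(t,x)+O(\delta s^2),\qquad W=v(\ell)+i\alpha .
\]
At $\delta=0$ this reads $X=(t,x)$, $W=\om+i\alpha$. Let $\mathsf X_j=\p_{x_j}-\om_j\p_{x_n}$. In the new coordinates define, for $1\le j\le m$,
\begin{align*}
a_0^\flat&=\tau\p_\tau,& b_0^\flat&=\tfrac\tau2\big(T+i\alpha\cdot\mathsf X+\tfrac12|\alpha|^2\p_{x_n}\big),\\
a_j^\flat&=\tfrac12(\p_{\om_j}-i\p_{\alpha_j}),& b_j^\flat&=\tfrac\tau2(\mathsf X_j-i\alpha_j\p_{x_n}).
\end{align*}
These agree with $a_k,b_k$ at $\delta=0$. The \emph{graded frame} at angular scale $\rho$ is
\[
\mathfrak E_\rho=\{sT,\ s\p_s,\ \p_{\arg\tau},\ \rho\p_\om,\ \rho\p_\alpha,\ s\rho\mathsf X,\ s\rho^2\p_{x_n}\}.
\]

\begin{lemma}\label{graded}
Let $\rho$ be either a constant with $h^{1/2}\le\rho\lesssim1$, or $(h/s)^{1/2}$. Each of
\[
a_0-a_0^\flat,\quad b_0-b_0^\flat,\quad\rho(a_j-a_j^\flat),\quad\rho(b_j-b_j^\flat)
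\]
is a combination of the fields in $\mathfrak E_\rho$ whose coefficients, together with all their $\mathfrak E_\rho$-derivatives, are $O(\delta(1+|\alpha|/\rho)^2)$.
\end{lemma}

\begin{proof}
By \eqref{AB}, the coefficients of $a_k-a_k^\flat$ and $b_k-b_k^\flat$ in the frame $\mathfrak E_1$ are smooth up to $s=0$ and vanish at $\delta=0$. The form $\theta$ annihilates every field of the frame but the last. Since $\delta^N\rho^{-2}\lesssim\delta$, Taylor's formula in $\alpha$ reduces the lemma to two statements modulo $\delta^N$:
\begin{itemize}
\item[(i)] on $\alpha=0$, $a_0$ and $b_0$ are combinations of $\tau\p_\tau$ and $T$;
\item[(ii)] $\theta(a_k)$ and $\theta(b_k)$ are $O(|\alpha|)$, and they are $O(|\alpha|^2)$ if $k=0$.
\end{itemize}

By Lemma \ref{formal}(3), $\gamma(\mathbf r,\ell)$ solves \eqref{loop} with $W=v(\ell)$ up to $O(\delta^N)$. By the contraction property, $\mathbf D=\mathbf X-\gamma(\mathbf r,\ell)\equiv0$ on $\alpha=0$. The field $\zeta\tau\p_\tau-\frac\tau2\p_r$, taken with $\ell$ and $\alpha=0$ fixed, annihilates $\gamma(\mathbf r,\ell)$. It acts on $w,\bar w$ as $\zeta a_0-b_0$ does. Since $\p_X\mathbf X$ is invertible, the two fields are congruent. This proves (i).

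Next we claim that $\xi(\mathbf r,\ell)\cdot\p_\alpha\mathbf X\equiv0$ on $\alpha=0$. By Lemma \ref{formal}(4), on $|\mu|=R$ this function is congruent to $\tilde\xi(\mathbf r,\ell)\cdot\p_\alpha G^\flat(\Gamma(\mathbf X))$. The latter is bounded and holomorphic for $|\mu|>R$, because $G^\flat(\mu\nn(W)/2+O(1))$ is. So our function has no positive Laurent coefficients. As $\Gamma$ is real, replacing $\alpha$ by $-\alpha$ exchanges $u$ and $u^*$. Hence the function is odd under $\mu\mapsto-s^2/\mu$, and all its coefficients vanish.

Thus $\mathbf D=O(|\alpha|)$ and $\xi\cdot\mathbf D=O(|\alpha|^2)$, where $\xi=\xi(\mathbf r,\ell)$. Let $V=\zeta a_k-b_k$ with $|\zeta|=1$. From $V\mathbf X=0$ we get
\[
\theta(V)\equiv-\xi\cdot V\mathbf D=-V(\xi\cdot\mathbf D)+\mathbf D\cdot V\xi=O(|\alpha|).
\]
If $k=0$, then $V\alpha$ and $V\xi$ are $O(|\alpha|)$ by the proof of (i). This proves (ii).
\end{proof}

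\section{Majorants via a degenerate Monge--Amp\`ere equation}\label{s4}

We recall some quaternionic linear algebra \cite{AV}. Let $\jmath$ be the antilinear algebra map with $\jmath e^k=e^{\bar k}$ and $\jmath e^{\bar k}=-e^k$. A two-form is \emph{real} if $\jmath$ fixes it, and \emph{nonnegative} if it is a sum of forms $\chi\wedge\jmath\chi$. Put $\beta=\sum e^k\wedge e^{\bar k}$, and identify top forms with functions by $\beta^n=1$.

Real forms are diagonal in a quaternionic orthonormal basis, and $\chi\wedge\jmath\chi\le|\chi|^2\beta$. A product of $n$ nonnegative forms is nonnegative. Hence, if $\Theta$ is a product of $n-1$ of them,
\begin{equation}\label{CS}
|\chi_1\wedge\chi_2\wedge\Theta|^2\le(\chi_1\wedge\jmath\chi_1\wedge\Theta)(\chi_2\wedge\jmath\chi_2\wedge\Theta).
\end{equation}

For real $U$ we have $\jmath dU=d'U$, and $dd'U$ is real by \eqref{dd}. For $c=(c^k,c^{\bar k})\in\C^{2n}$ put $\jmath c=(-\overline{c^{\bar k}},\overline{c^k})$ and
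\begin{equation}\label{Lc}
\begin{gathered}
L_cU=dd'U(c,\jmath c)=\Re(Z\bar Z+Z'\bar Z')U,\\
Z=\sum(c^ka_k+c^{\bar k}\bar b_k),\qquad Z'=\sum(c^{\bar k}\bar a_k-c^kb_k).
\end{gathered}
\end{equation}
In $L_c$ the vector $c$ is never differentiated. Note that $\beta(c,\jmath c)=|c|^2$.

We have $\beta=dd'\varphi$ for $\varphi=2(\Re w_0)^2+|W|^2$. Choose $M\approx\log^2(1/h)$ with $\varphi\le M/2$ on $\cD$, and put $\kappa=M^{-2}$. Integrals in this section use Lebesgue measure in $(X,w)$.

\begin{proposition}\label{major}
Let $g\ge0$ be smooth and supported in $\cD'=\{\operatorname{dist}(\cdot,\cD^c)\ge1\}$, and let $\eta>0$. If $h$ is small, there is a Lipschitz function $0\le U\le\kappa^{-1}\sup g$ with $dd'U\in L^\infty(\cD)$ such that
\begin{equation}\label{MA}
\varpi:=\kappa U\beta-dd'U\ge0,\qquad\varpi^n=g^n\qquad\text{a.e. on }\cD',
\end{equation}
and
\begin{equation}\label{Ln}
\int_\cD\psi_0^{1-\e}(U-\eta)_+^n\lesssim M^{n+1}\int_\cD\psi_0^{1-\e}g^n .
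\end{equation}
\end{proposition}

For existence we use a classical theorem on degenerate Bellman equations, in which the discount has to dominate the derivatives of the diffusion matrix.

\begin{theorem}[\cite{Lions}; see also \cite{Kry}]\label{bell}
Let $\Sigma(x,\mathsf v)$, $k(x,\mathsf v)$ and $f(x,\mathsf v)$ be continuous, with $\mathsf v$ in a compact set, and bounded in $C^2(\R^D)$ uniformly in $\mathsf v$. Suppose that the first and second $x$-derivatives of the matrix $\Sigma$ are at most $\epsilon_1\le1$, and that $\inf k$ is at least a large dimensional multiple of $\epsilon_1$. Let
\[
U(x)=\sup\mathbb E\int_0^\infty f\,e^{-\int_0^tk}\,dt
\]
be the value function of the controlled diffusion with generators $\Sigma\Sigma^{\mathsf T}:D^2$. Then $U$ is bounded, Lipschitz and semiconvex, $\Sigma\Sigma^{\mathsf T}:D^2U\in L^\infty$ uniformly in $\mathsf v$, and $\sup_{\mathsf v}(\Sigma\Sigma^{\mathsf T}:D^2U-kU+f)=0$ almost everywhere.
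\end{theorem}

\begin{proof}[Proof of Proposition \ref{major}]
\emph{Step 1: existence.} Since $L_c$ annihilates $X$ and $w$, it has no first order part in these coordinates. As controls take a quaternionic orthonormal basis $c_1,\dots,c_n$ together with weights $\lambda_i\ge0$ of sum one. Take the generator $\sum\lambda_iL_{c_i}$ and $f=ng\prod\lambda_i^{1/n}$.

To extend the coefficients to the whole space, cut off the main term of \eqref{AB} in $w$, and the error terms in $(X,w)$, leaving both unchanged on $\cD$. In the variables $(\delta^{1/2}X,w)$ we then have $\epsilon_1\lesssim\delta^{1/2}\ll\kappa$.

Let $K$ be large. Choose a smooth bounded $k\ge\kappa$ which equals $\kappa$ at distance at least $1/K$ from $\cD^c$ and is much larger than $K^2$ on $\cD^c$. Theorem \ref{bell} gives $U$. Where $k=\kappa$, the Bellman equation reads
\[
\inf\Big(\sum\lambda_i\varpi(c_i,\jmath c_i)-ng\prod\lambda_i^{1/n}\Big)=0 .
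\]
By Hadamard's inequality and the arithmetic--geometric mean inequality, this says that $\varpi\ge0$ and $\varpi^n=g^n$.

Let $l$ be the signed distance to a face of $\cD$, negative inside. Put $F(l)=K^{-1}-l$ for $l\le0$ and $F(l)=K^{-1}e^{-Kl}$ for $l\ge0$. Then $\kappa^{-1}(\sup g)F(l)$ is a $C^{1,1}$ supersolution for every control, so it bounds $U$ by It\^o's formula. For $K$ large, $\{U\ge\eta/2\}$ is therefore a compact subset of the interior of $\{k=\kappa\}$. All remaining integrals are over $\{U>\eta\}$, and no constant below depends on $K$.

\emph{Step 2: rules of integration.} By \eqref{AB}, a compactly supported form $\Theta$ of degree $2n-1$ satisfies
\[
\int d\Theta=\int\vartheta\wedge\Theta,\qquad\int d'\Theta=\int\vartheta'\wedge\Theta,
\]
where the one-forms $\vartheta,\vartheta'$ are $O(\delta)$ in $C^1$. By \eqref{dd},
\[
d(\varpi^k)=k\kappa\,dU\wedge\beta\wedge\varpi^{k-1},
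\]
and likewise for $d'$. These rules apply to our $U$. Indeed $\nabla U$ is bounded, so by Friedrichs' commutator lemma the mollifications $U_i$ satisfy $dd'U_i\to dd'U$ in every $L^q_{\rm loc}$ with $q<\infty$.

Let $\psi=\psi_0^{1-\e}(M-\varphi)^\e$. By Lemma \ref{weight} and the concavity of the geometric mean,
\begin{equation}\label{Ups}
\Upsilon:=-dd'\psi\ge\e M^{-1}\psi\beta,\qquad|d\psi|\lesssim\psi .
\end{equation}
Put $\hat U=(U-\eta)_+$, $\Theta_k=\Upsilon\wedge\varpi^{k-1}\wedge\beta^{n-1-k}$, and
\[
J_k=\int\hat U^{n-k}\,\Upsilon\wedge\varpi^k\wedge\beta^{n-1-k},\qquad G_k=\int\hat U^{n-k-1}dU\wedge d'U\wedge\Theta_k .
\]

\emph{Step 3.} We adapt an argument of B{\l}ocki \cite{Blo} to show that
\begin{equation}\label{chain}
J_{k-1}\lesssim MG_k\lesssim MJ_k,\qquad1\le k\le n-1 .
\end{equation}
Write $J_{k-1}=\int\hat U^{n-k+1}dd'\varphi\wedge\Theta_k$ and integrate by parts. Since $|d'\varphi|\lesssim M^{1/2}$, \eqref{CS} gives
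\[
J_{k-1}\lesssim M^{1/2}\big((G_kJ_{k-1})^{1/2}+\kappa(G_{k-1}J_{k-2})^{1/2}+\delta J_{k-1}\big).
\]
The middle term is absent when $k=1$. For $k>1$ it contributes $O(\kappa MJ_{k-1})$ by induction. Absorbing the small terms gives the first inequality in \eqref{chain}.

For the second, use $\varpi\ge-dd'U$ and integrate by parts:
\[
J_k\ge(n-k)G_k-\int\hat U^{n-k}d'U\wedge d\Theta_k-\int\hat U^{n-k}\vartheta\wedge d'U\wedge\Theta_k .
\]
The form $-d'U\wedge d\Theta_k$ is $(k-1)\kappa\,dU\wedge d'U$ times a product of nonnegative forms, so it is nonnegative. The last integral is $O(\delta(G_kJ_{k-1})^{1/2})=O(\delta M^{1/2}G_k)$. This proves \eqref{chain}.

\emph{Step 4.} Let $\Theta=\varpi^{n-1}$ and $\chi=d\psi-\psi\vartheta$. Let $0\le F\le1$ be smooth, increasing and zero on $(-\infty,\eta]$. Integrate $-\psi F(U)dd'U\wedge\Theta$ by parts. The terms in which $d$ falls on $F(U)$ or on $\Theta$ are nonnegative. Letting $F$ increase to $\mathbf 1_{(\eta,\infty)}$, we obtain
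\[
\int\psi g^n\ge\int\chi\wedge d'\hat U\wedge\Theta
=\int\hat U\,(d'\chi-\vartheta'\wedge\chi)\wedge\Theta-\int\hat U\,\chi\wedge d'\Theta .
\]
Here $d'\chi-\vartheta'\wedge\chi=\Upsilon+O(\delta\psi)$. By \eqref{Ups}, the first integral on the right is $(1+O(\delta M))J_{n-1}$. By \eqref{CS}, \eqref{Ups} and \eqref{chain}, the second is
\[
O\big(\kappa M(G_{n-1}J_{n-2})^{1/2}\big)=O(\kappa M^{3/2}J_{n-1}).
\]
Hence $J_{n-1}\lesssim\int\psi g^n$. Finally $\int\psi\hat U^n\lesssim MJ_0\lesssim M^nJ_{n-1}$, which gives \eqref{Ln}.
\end{proof}

\section{The critical square function estimate via an almost conserved current}\label{s5}

We now prove Proposition \ref{model}. We use the adapted coordinates and the measure $dt\,dx\,d\om\,d\alpha\,d(\arg\tau)\,ds/s$, which is comparable to the one in Section \ref{s4}. Fix an open interval $I_1\Subset I_0$ containing $I'\cup\{0\}$, a small constant $s_1$, and a large $L$. Put $s_0=h^{1-\e}$. We consider $t$ near $I_1$ and $s_0\lesssim s\lesssim s_1$. Unless stated otherwise $\rho=(h/s)^{1/2}$, so that $\rho\lesssim\rho_0:=h^{\e/2}$. The letter $u$ denotes one of the $u_\nu$ or their sum.

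\subsection{Wave packet transforms}
Let $\mm=(t_*,s,x_*,\om_*)$, and let $(x(t),\om(t))$ be the ray through $(t_*,x_*,\om_*)$. The \emph{chart} at $\mm$ with scale $\rho$ is
\begin{gather*}
t=t_*+s\hat t,\qquad\tau=s\hat\tau,\qquad\om=\om(t)+\rho\hat\om,\qquad\alpha=\rho\hat\alpha,\\
x'=x'(t)+s\rho\hat x',\qquad x_n=x_n(t)-s\rho\,\om(t)\cdot\hat x'+s\rho^2\hat x_n .
\end{gather*}
At fixed time this is a Heisenberg translation and dilation, with homogeneous norm $\mathsf r=(|\hat x'|^4+\hat x_n^2+|\hat\om|^4)^{1/4}$. In the chart $s\rho\mathsf X=\p_{\hat x'}-\hat\om\p_{\hat x_n}$. On bounded sets of $(x,\om)$,
\begin{equation}\label{sT}
sT=\p_{\hat t}+(\hat\om+O(\delta\mathsf r))\cdot\p_{\hat x'}-\big(\tfrac12|\hat\om|^2+O(\delta\mathsf r^2)\big)\p_{\hat x_n}+O(\delta\mathsf r)\cdot\p_{\hat\om},
\end{equation}
and the errors are $O(\delta)$ in $C^\infty$ where $\mathsf r\lesssim1$. Only the coefficient of $\p_{\hat x_n}$ needs comment. It equals $\rho^{-2}$ times
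\[
H(t,x,\om)-H(t,x(t),\om(t))-(\om-\om(t))\cdot H_\om+\dot\om(t)\cdot(x'-x'(t)),
\]
and the linear terms here add up to $s\rho^2\hat x_nH_{x_n}$.

A \emph{window} is a function $b(\xi_n,v)$, supported in a fixed compact range of $\xi_n>0$, which may also depend on the point $(t,x,\om,\alpha,\tau)$. We require all its derivatives in $\xi_n$, $v$ and $\mathfrak E_\rho$ to decay rapidly in $|v|+|\alpha|/\rho$. Put
\[
F_b=b\Big(\xi_n,\frac{\xi'/\xi_n-\om}\rho\Big)(hD)\,u(t,x).
\]
With $W=\om+i\alpha$, the function $F_0$ in \eqref{F0} is $F_b$ for $b=e^{-\xi_n(|v|^2+|\alpha/\rho|^2)/2}$, cut off in $\xi_n$ away from the frequencies of $u$.

Every $F_b$ is negligible unless $|\alpha|\le1$ and $|\ell|\le C_1/4$, for a suitable constant $C_1$. All integrals in $(x,\om)$ may therefore be restricted to $|\ell|\le C_1$, and we do so without further mention. We take $C_0$ much larger than $C_1$. For a large $N_0=N_0(n)$ define
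\[
\cM(\mm)=h^{2L}+\iint(1+\mathsf r^4)^{-N_0}|F_0|^2\,d\hat x\,d\hat\om,
\]
where $F_0$ is evaluated in the chart at $\mm$ with $\hat t=0$, $\hat\tau=1$ and $\hat\alpha=0$.

\begin{lemma}\label{window}
\begin{enumerate}
\item If $E\in\mathfrak E_\rho$, then $EF_b=F_{Eb+E^\flat b}+(\delta+s)F_{b'}$ up to a negligible term. Here $b'$ is a window, and $E^\flat$ is the operator on windows given by the flat equation $H=|\om|^2/2$, $q_0=0$.
\item $|F_b|^2\lesssim(1+|\alpha|/\rho)^{-N_0}\cM$. Moreover, $\cM$ changes by a bounded factor if $\hat\alpha=0$ is replaced by any fixed $|\hat\alpha|\le2$.
\item $|sT\cM|+|s\p_s\cM|\lesssim\cM$. At fixed $(t,s)$, $\cM$ changes by at most a factor $O((1+\mathsf r)^{C})$ over a distance $\mathsf r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $E\ne sT$ this is exact with $b'=0$. For example, $s\rho\mathsf X_j$ and $s\rho^2\p_{x_n}$ multiply the window by $i\xi_nv_j$ and $i\xi_n$. By \eqref{eq} and the composition formula, $s\p_t$ produces the symbol
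\[
-\frac{is}h\,bq-s\,\p_\xi b\cdot\p_xq
\]
modulo windows of size $\delta+s$. Indeed each $h\p_\xi$ contributes $h/\rho=(hs)^{1/2}$, and $\p_xq=O(\delta)$. Write $\xi=\xi_n(\om+\rho v,1)$. Then
\begin{align*}
q&=\xi_n(H-\om\cdot H_\om)+\xi'\cdot H_\om+\tfrac12\xi_n\rho^2|v|^2+O(\delta\rho^2|v|^2),\\
\p_\xi b\cdot\p_xq&=\rho^{-1}\p_vb\cdot(H_{x'}-\om H_{x_n})+O(\delta).
\end{align*}
The $\p_x$ terms of $sT$ cancel the part of $q$ that is linear in $\xi$. The $\p_\om$ terms cancel the main term of the second line. What remains is $E^\flat b=-\frac i2\xi_n|v|^2b$.

(2) For any $|\hat\alpha|\le2$,
\[
b=\int b_{\hat\om}\,e^{-\xi_n(|v-\hat\om|^2+|\hat\alpha|^2)/2}\,d\hat\om,\qquad
b_{\hat\om}=(\xi_n/\pi)^{m/2}e^{\xi_n(|\hat\alpha|^2-|v-\hat\om|^2)/2}\,b .
\]
The variables dual to $(\xi_nv,\xi_n)$ are $\hat x$, and the kernel of the multiplier $b_{\hat\om}$ decays rapidly in $(\hat x,\hat\om,\alpha/\rho)$. The Cauchy--Schwarz inequality gives the first claim for each choice of $\hat\alpha$. The second follows because the Heisenberg convolution of $(1+\mathsf r^4)^{-N_0}$ with itself is bounded by a multiple of the same weight.

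(3) Differentiate the integral defining $\cM$. Use \eqref{sT} to write $\p_{\hat t}$ in terms of $sT$, and integrate by parts. The resulting derivatives of the weight are bounded by the weight. The derivatives of $F_0$ are controlled by (1), (2) and the convolution inequality. The same applies to $s\p_s$. The last claim is the quasi-triangle inequality.
\end{proof}

\subsection{The current}
Let $F_j^\pm$ be the transform whose window is that of $F_0$ multiplied by $\frac12(v_j\pm i\alpha_j/\rho)$. Define
\begin{equation}\label{c}
c^0=-i\overline{F_0},\quad c^j=-i\rho\overline{F_j^+},\quad c^{\bar0}=\frac\tau s\overline{F_0},\quad c^{\bar j}=\frac\tau s\rho\overline{F_j^-},
\end{equation}
and put
\[
\mathcal A=\rho^{-2m}L_c,\qquad\cL=(s\p_t)^2+(s\p_s)^2 .
\]

\begin{lemma}\label{current}
If $\chi(t,s)$ and its derivatives under $s\p_t,s\p_s$ are $O(1)$, then the formal adjoint of $\mathcal A$ satisfies
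\[
\mathcal A^*\chi=\rho^{-2m}\Big(\tfrac12|F_0|^2\cL\chi+O\big((\delta+s)(1+|\alpha|/\rho)^{-N_0}\cM\big)\Big).
\]
\end{lemma}

\begin{proof}
First consider the flat equation, with $\delta=0$ and $q_0=0$. We claim that $\mathcal A^*=\mathcal A$. This is the conservation law of \cite{OAI}.

Use the holomorphic coordinates $\mathbf w=\tau^{1/2}(1,W)$. Let $\mathbf n$ be the symmetric bilinear map with $\mathbf n(\mathbf w,\mathbf w)=\tau\nn(W)$. In these coordinates $a_k=\p_{\mathbf w_k}$ and $b_k=\mathbf n(e_k,\mathbf w)\cdot\p_X$. A mode of $u$ with slope $\tilde\om=\xi'/\xi_n$ has space-time frequency $\tilde\xi=\xi_n(-|\tilde\om|^2/2,\tilde\om,1)$, and
\begin{equation}\label{null}
\tilde\xi\cdot\mathbf n(\mathbf w,\mathbf z)=-\tfrac12\xi_n(\mathbf w'-\tilde\om\mathbf w_0)\cdot(\mathbf z'-\tilde\om\mathbf z_0).
\end{equation}
Multiply each mode by $(1,\tilde\om)$, and evaluate the resulting entire function at $X-i\mathbf n(\mathbf w,\bar{\mathbf w})$. Call the result $f=(f_0,\dots,f_m)$. Then $f_0=F_0$. The fields $a_k+i\bar b_k$ and $\bar a_k+ib_k$ annihilate $X-i\mathbf n(\mathbf w,\bar{\mathbf w})$, and hence $f$. Taking $\mathbf z=(1,\tilde\om)$ in \eqref{null} gives $\sum b_kf_k=\sum\bar b_kf_k=0$. It follows that
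\[
Z=-i\sum\bar f_k(a_k+i\bar b_k),\qquad Z'=\sum\bar f_k(\bar a_k+ib_k)
\]
annihilate $f$ and are divergence free. By the first property, $\Re(Z\bar Z+Z'\bar Z')$ is the operator \eqref{Lc} for the vector $(-i\bar f,\bar f)$. By the second, it is symmetric for Lebesgue measure in $(X,\mathbf w)$.

In the coordinates $w$ this vector becomes $2/\mathbf w_0$ times \eqref{c}, and the measure acquires the density $s^{m+1}/4$. No first order term is created, since \eqref{Lc} annihilates holomorphic functions of $w$. This proves the claim. Also $a_0\bar a_0+\bar b_0b_0=\cL/4$ on functions of $(t,s)$, so $L_c\chi=\frac12|F_0|^2\cL\chi$.

In the general case, use Lemma \ref{graded} to write
\[
\mathcal A=\sum A^{EE'}EE'+\sum A^EE,\qquad E,E'\in\mathfrak E_\rho,\quad A^{EE'}=A^{E'E}.
\]
The coefficients are sums of products $\rho^{-2m}F_b\overline{F_{b'}}$, whose windows differ from the flat ones by $O(\delta)$. Put $E^\dagger=E+\operatorname{div}E$, and note that $\operatorname{div}E=O(\delta)$. Then
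\[
\mathcal A^*-\mathcal A=2\sum_{E'}\Big(\sum_EE^\dagger A^{EE'}-A^{E'}\Big)E'+\sum_{E,E'}E^\dagger E'^\dagger A^{EE'}-\sum_EE^\dagger A^E .
\]
Expand the coefficients by Lemma \ref{window}(1). Up to terms with a factor $\delta+s$, we get expressions that depend only on $u(t,\cdot)$. They are the same as for the flat solution with these data at time $t$, so they vanish by the claim. Lemma \ref{window}(2) bounds the other terms, and also the error in the formula for $\mathcal A\chi$.
\end{proof}

\subsection{Averages of the majorant}
Let $U$ be given by Proposition \ref{major}, with $\sup g\le h^{-C}$. Let $Q(\mm,\rho)$ be the set $|\hat t|,|\log|\hat\tau||,\mathsf r,|\hat\alpha|\le1$ in the chart. Write $\bar U(\mm,\rho)$ for the average of $U$ over it, and $\bar U(\mm)$ for this average when $\rho=(h/s)^{1/2}$.

\begin{lemma}\label{harnack}
Let $A$ be a large constant and $(h/s)^{1/2}\le\rho\lesssim1$. In the chart at $\mm$, the average of $U$ over the ball of radius $A/3$ is bounded by a constant times $\bar U(\mm,\rho)$. It is also bounded by a constant times $\inf_BU$, where $B$ is a small ball about the point with $\hat\alpha=e_1/2$ and all other coordinates zero. Balls are taken in $(\hat t,\log|\hat\tau|,\hat x,\hat\om,\hat\alpha)$, with $\arg\tau$ free. For small $h$ the constants depend only on $n$ and $A$.
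\end{lemma}

\begin{proof}
By \eqref{MA}, the sum of squares $\Delta=L_{e_0}+\rho^2\sum_jL_{e_j}$ satisfies $\Delta U\le U$. By Lemma \ref{graded} and \eqref{sT}, its vector fields are $O(\delta)$-close in the chart to the flat ones. The flat fields include $\p_{\hat\alpha}$, and they span the tangent space where $\hat\alpha\ne0$.

Let $\varrho$ be the distance to the centre of $B$. Outside $B$, at least one of the fields applied to $\varrho^2$ is bounded away from zero. So for a large fixed $k$, the function $\chi=(A^2-\varrho^2)_+^k$ satisfies $\Delta^*\chi-\chi\ge(A^2-\varrho^2)_+^{k-2}$ outside $B$. Since $\int U(\Delta^*\chi-\chi)\le0$, we get $\int_{\varrho<A/2}U\lesssim\int_BU$. As $B\subset Q(\mm,\rho)$, this is the first claim. Near $B$ the operator is uniformly elliptic, and the second claim follows from the weak Harnack inequality \cite[Theorem 8.18]{GT}.
\end{proof}

In particular $\bar U(\mm,2\rho)\le C\bar U(\mm,\rho)$. By iteration and \eqref{sT}, $\bar U$ has the same properties as $\cM$. It changes by at most $O((1+\mathsf r)^C)$ over a distance $\mathsf r$ at fixed $(t,s)$. It changes by a bounded factor if $s$ is doubled, or if $\mm$ moves along its ray for a time $s$.

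The trace of $\varpi$ is at least $ng$. Testing this inequality against a bump function in the chart of scale $1$ gives
\begin{equation}\label{low}
\frac1{|Q(\mm,1)|}\int_{Q(\mm,1)}g\lesssim\bar U(\mm,1)\lesssim\rho^{-C}\bar U(\mm).
\end{equation}

Define
\[
\Psi_u(t,s)=h^L+\rho^{-m}\iint\bar U\cM\,dx\,d\om .
\]
This function changes by a bounded factor on unit balls of the hyperbolic half-plane $\{(t,s):s>0\}$.

\begin{proposition}\label{compare}
For every compact $I''\subset I_1$,
\[
\int_{I''}\Psi_u(t,s_0)\,dt\lesssim h^{-\e}\Psi_u(0,s_1),\qquad\Psi_u(0,s_1)\lesssim h^{-\e}\Psi_u(0,2s_0).
\]
\end{proposition}

\begin{proof}
Let $\Phi(t,s)=h^L+\rho^{-2m}\int U|F_0|^2\,dx\,d\om\,d\alpha\,d(\arg\tau)$. If $N_0$ is large, the polynomial growth of $\bar U$ and Lemma \ref{window}(2) give
\[
\Psi_u\lesssim h^L+\rho^{-m}\iint\bar U\,|F_0|^2\big|_{\alpha=\rho\hat\alpha}\,dx\,d\om\qquad(|\hat\alpha|\le2).
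\]
Average over $\hat\alpha$ near $e_1/2$, where $U\gtrsim\bar U$. This gives $\Psi_u\lesssim\Phi$. Conversely, let $\mathfrak B$ be a small hyperbolic ball about $(t,s)$. Covering by the sets $Q(\mm,2^k\rho)$ gives
\begin{equation}\label{err}
\int_{\{(t',s')\in\mathfrak B\}}\rho^{-2m}U\,(1+|\alpha|/\rho)^{-N_0}\cM\lesssim s\,\Psi_u(t,s).
\end{equation}

By \eqref{MA}, $\mathcal AU\le\kappa\rho^{-2m}|c|^2U$. Integrate this against a bump function $\chi\ge0$ adapted to $\mathfrak B$, with a cutoff in $(\ell,\alpha)$ whose derivatives produce negligible terms. Lemma \ref{current} and \eqref{err} give
\begin{equation}\label{weak}
\iint\Phi\,\cL\chi\,\frac{dt'\,ds'}{s'}\lesssim(\kappa+\delta+s)\,s\,\Psi_u(t,s).
\end{equation}

Now $\cL=s^{-1/2}(\Delta_{\rm hyp}+\frac14)s^{1/2}$. Let $k\geq0$ be a smooth function of the hyperbolic distance with small support. Then $\cL$ has the same effect on either argument of $(ss')^{-1/2}k$. Put
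\[
\tilde\Phi(t,s)=\iint(ss')^{-1/2}k\,\Phi(t',s')\,\frac{dt'\,ds'}{s'} .
\]
The estimates above give $\tilde\Phi\approx\Psi_u$ and $|s\p_s\tilde\Phi|\lesssim\tilde\Phi$. By \eqref{weak}, for small $h$,
\[
\cL\tilde\Phi\le(\e^2+C_2s)\tilde\Phi\qquad\text{on }I_1\times[s_0,s_1].
\]

Let $\mathsf e>0$ be the first Dirichlet eigenfunction of $I_1$. For a sufficiently large $C_3$ let $\mathsf y$ solve
\[
(s\p_s)^2\mathsf y=(\e^2+C_3s)\mathsf y,\qquad\mathsf y(s_0)=0,\qquad s_0\mathsf y'(s_0)=1 .
\]
Then $\mathsf y(2s_0)\ge\log2$, and Gronwall's inequality gives $\mathsf y(s_1)+\mathsf y'(s_1)\lesssim h^{-\e}$.

The function $\mathsf f(s)=\int\tilde\Phi\,\mathsf e\,dt$ satisfies $(s\p_s)^2\mathsf f\le(\e^2+C_3s)\mathsf f$. So $s(\mathsf f'\mathsf y-\mathsf f\mathsf y')$ is nonincreasing, and
\[
\mathsf f(s_0)\le s_1(\mathsf f\mathsf y'-\mathsf f'\mathsf y)(s_1)\lesssim h^{-\e}\tilde\Phi(0,s_1).
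\]
This is the first assertion. For the second, $\mathsf e(t)\mathsf y(s)$ is a subsolution which vanishes on three sides of the rectangle. On the fourth side $\tilde\Phi\approx\tilde\Phi(0,s_1)$. The maximum principle gives $\tilde\Phi\gtrsim h^\e\tilde\Phi(0,s_1)\,\mathsf e\,\mathsf y$, and we evaluate at $(0,2s_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Let $u=\sum u_\nu$. Since $(p_n/2)'=n$, it suffices to bound $\int V|u|^2$, where $V\ge0$, $\|V\|_n=1$, and $V$ is supported in a fixed bounded part of $I'\times\R^n$.

Let $\tilde V$ be the convolution of $V$ with a normalized bump function whose radius is a large multiple of $s_0$. Let $g$ be $\tilde V$ times a cutoff to a large bounded range of $(\log(s/s_0),\om,\alpha)$. Take $U$ from Proposition \ref{major} with $\eta=h^L$. Since $0\notin I'$, we have $\psi_0\approx1$ on the support of $g$. On the other hand $\psi_0\approx s_0^{-1}$ where $|t|\lesssim s_0\approx s$. So \eqref{Ln} and H\"older's inequality give the trace estimate
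\begin{equation}\label{trace}
\iint\bar U(0,2s_0,x,\om)^n\,dx\,d\om\lesssim h^{-C\e}.
\end{equation}

At $s=s_0$, the function $u$ is itself $F_b$ for a window whose relevant seminorms are $O(\rho_0^{-C})$. By Lemma \ref{window}, $|u(t,x)|^2\lesssim\rho_0^{-C}\cM(t',s_0,x',\om)$ whenever $|\om|\le1$ and $(t',x')$ is within $s_0$ of $(t,x)$. By \eqref{low}, $\rho_0^{-C}\bar U(t',s_0,x',\om)$ dominates the average of $V$ over the $s_0$-ball about $(t',x')$. Hence, with $I''$ slightly larger than $I'$,
\[
\int V|u|^2\lesssim h^{-C\e}\int_{I''}\Psi_u(t,s_0)\,dt\lesssim h^{-C\e}\Psi_u(0,s_1).
\]
By \eqref{overlap}, and then by Proposition \ref{compare} for each $u_\nu$ with the same $U$,
\[
\Psi_u(0,s_1)\lesssim h^{-C\e}\sum_\nu\Psi_{u_\nu}(0,s_1)\lesssim h^{-C\e}\sum_\nu\Psi_{u_\nu}(0,2s_0).
\]
At $(0,2s_0)$, the function $\cM$ belonging to $u_\nu$ is at most $h^{2L}$ plus $\rho_0^{-C}$ times the convolution of $|u_\nu(0)|^2$ with one fixed probability density. By H\"older's inequality and \eqref{trace}, the last sum is
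\[
\lesssim h^{-C\e}\Big\|\sum_\nu|u_\nu(0)|^2\Big\|_{p_n/2}+h^{L-C}.
\]
Since $L$ is arbitrary, the proposition follows.
\end{proof}

\section{Necessity of the conditions via Jacobi fields}\label{s6}

Fix a ray, and choose coordinates in which it is given by $\xi=e_n$ and $\p_\xi\phi(z,e_n)=0$. Let $S(t)=\p^2_{\xi'}\phi$ along it. By $\mathbf H_2$, $S'(t)$ is definite. The contact hyperplane is $\{(y',\eta)\}=\R^{2m}$, with
\[
\Lambda(t)=\{y'=S(t)\eta\},\qquad\Lambda_Y=\{y'=0\}.
\]
The \emph{Jacobi fields} $y'-S(t)\eta$ solve a linear second order system. Multiplying them by a suitable invertible matrix function of $t$ removes the first order term and gives $J''+\mathsf R(t)J=0$. For an $m$-dimensional subspace $\Pi\subset\R^{2m}$, let $J_\Pi(t):\Pi\to\R^m$ be evaluation at time $t$, with singular values $\varsigma_i(t)$.

Part (2) of the next lemma is the mechanism behind the examples of \cite{Bou,GuoWZ}.

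\begin{lemma}\label{jacobi}
\begin{enumerate}
\item The Jacobi curve lies in a circle if and only if $\mathsf R$ is scalar. If $\mathsf R(0)$ is not scalar, there is $\Pi$ whose singular values near $t=0$ are comparable to $1,|t|,\dots,|t|,|t|^3$.
\item Let $P=S^{-1}$. The Jacobi curve lies in a circle through $\Lambda_Y$ if and only if $P''$ is a multiple of $P'$ wherever $P$ is defined. If this fails at $t=0$, there is $\Pi$ transverse to $\Lambda_Y$ with $\det J_\Pi(t)=O(|t|^{m+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\mathsf R$ is scalar, the solutions are $a(t)e+b(t)e'$ with $e,e'\in\R^m$. Those vanishing at a given time form a point of one fixed circle.

Otherwise, choose a basis $e,\mathsf R(0)e,e_3,\dots,e_m$. Let $\Pi$ be spanned by the solutions $J_1,\dots,J_m$ with initial data $(e,0),(0,e),(0,e_3),\dots,(0,e_m)$. Then $J_2-tJ_1=t^3\mathsf R(0)e/3+O(t^4)$, which gives the singular values. In particular $\det J_\Pi$ vanishes to order exactly $m+1$. This is impossible on a circle, where $\det J_\Pi$ is a nonvanishing multiple of a polynomial of degree at most $m$ in $r$.

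(2) As $S$ is monotone, $P$ is defined off a finite set. On each remaining interval, both conditions say that $P=P_0+r(t)P_1$. By (1) and the continuity of $\mathsf R$, the circles on different intervals coincide.

If $B=\frac12P'(0)^{-1}P''(0)$ is not scalar, choose a vector $e$ and a functional $l$ with $l(e)=0$ and $l(Be)=1$. Let $\Pi$ be the graph $\eta=(P(0)-P'(0)\,e\otimes l)y'$. Up to a nonvanishing factor, $\det J_\Pi$ is
\[
\det\big(e\otimes l+t\,\mathrm{Id}+t^2B+O(t^3)\big)=t^m\big(1-l(Be)+O(t)\big)=O(|t|^{m+1}).\qedhere
\]
\end{proof}

We pass to a linear model. Let $K=\lambda^c$ with $c>0$ small. Take
\[
f(y)=e^{i\lambda y_n}F(\lambda^{1/2}y')G(\lambda^{1/2}y_n),
\]
where $\widehat G$ is a fixed bump function and $F$ is localized in position and frequency to a ball of radius $K^C$. Use $\mathbf y=\lambda^{1/2}\p_\xi\phi(z,e_n)$ as the space coordinate. By nonstationary phase, $\mathscr Tf$ and $\mathscr Tf_\nu$ are negligible unless $|\mathbf y|\le K^{C}$. In that region
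\[
\phi(z,\lambda e_n+\lambda^{1/2}\eta)=\lambda\phi(z,e_n)+\mathbf y\cdot\eta+\tfrac12S(t)\eta'\cdot\eta'+O(\lambda^{-1/2}K^C).
\]
So, up to errors $O(\lambda^{-1/2}K^C)$, we have $|\mathscr Tf|=|u(t,\mathbf y')G(\mathbf y_n)|$, where $u(t)=e^{iS(t)D\cdot D/2}F$. With the same accuracy, the $\chi_\nu$ become smooth cutoffs to unit balls in $\eta'$. For $c$ small these errors do not matter. The inequalities under consideration thus imply the same inequalities for $u$, with loss $K^\e$. By Khinchine's inequality they hold for $\ell^2$-valued $F$.

Fix a Schwartz function with compactly supported Fourier transform. Let $u^0$ be the solution which at $t=0$ is its $L^2$-normalized dilate to width $b^{1/2}\le1$. Consider the translates of $u^0$ in phase space by the points of a unit lattice in $\Pi\cap B(0,K)$, each multiplied by $K^{-m/2}$. Let $D_t$ be the sum of their squared moduli.

For $|t|\le b$, a fixed proportion of the mass of $D_t$ lies in a set of volume $O(\prod_i(b^{1/2}+K\varsigma_i))$. Put $\gamma=p/2-1$. By H\"older's inequality,
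\begin{equation}\label{lb}
\iint D_t^{p/2}\gtrsim\int_{|t|\le b}\prod_i\big(b^{1/2}+K\varsigma_i(t)\big)^{-\gamma}\,dt .
\end{equation}
Let $D_t^{\rm sq}$ be the corresponding sum after the decomposition into unit frequency balls. Each piece is a packet of unit width. So $D_t^{\rm sq}$ is dominated by a convex combination of translates of $K^{-m}\sum_j(1+|\mathbf y'-J_\Pi(t)j|)^{-10m}$, with $j$ running over the lattice points. Hence
\begin{equation}\label{ub}
\iint(D_t^{\rm sq})^{p/2}\lesssim\int\prod_i\big(1+K\varsigma_i(t)\big)^{-\gamma}\,dt .
\end{equation}
At $p=p_n$ we have $\gamma=1/m$.

\begin{proof}[End of the proof of Theorem \ref{T1}]
Clearly (3) implies (2). Suppose that $(\mathbf B)$ fails. Take $\Pi$ from Lemma \ref{jacobi}(2), and let $b$ be a small constant. Since $\Pi$ is transverse to $\Lambda_Y$, the $p_n$-th power of the norm of the data is $\approx K^{-1}$. On the other hand, $\prod(1+K\varsigma_i)\lesssim K^{m-1}+K^m|t|^{m+1}$. Integrating over $|t|\le K^{-1/(m+1)}$ shows that \eqref{lb} is at least a constant times $K^{-1+1/(m(m+1))}$. So (2) fails for an operator which is elliptic at the point considered and has $\sigma<0$ close to $0$.
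\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T2}]
Suppose that $(\mathbf A)$ fails. Take $\Pi$ from Lemma \ref{jacobi}(1), and small neighbourhoods $\Omega\Subset\Omega'$ of the corresponding point. Let $b=K^{-2/5}$, so that $Kb^3=b^{1/2}$. Then \eqref{lb} is
\[
\gtrsim b\,(K^mb^{m+1})^{-1/m}=K^{-1+\frac2{5m}},
\]
whereas \eqref{ub} is
\[
\lesssim K^{-1}\int\big(|t|^{m-2}(K^{-1}+|t|^3)\big)^{-1/m}\,dt\lesssim K^{-1+\frac1{3m}}.
\]
Since $2/5>1/3$, \eqref{SF} fails.
\end{proof}

\begin{proof}[Proof of the corollaries]
For the phase $x\cdot\xi+tq(\xi)$, the matrix $S(t)$ is $t$ times a constant matrix, so $(\mathbf B)$ holds. Translation invariance and the decay of the kernel away from a bounded set turn the local estimate into the global one. This proves Corollary \ref{C1}; for $n=2$ it is contained in \cite{GLMX}.

In Corollary \ref{C2}, the contact hyperplane is the space of normal Jacobi fields along a geodesic, $\Lambda(t)$ consists of those vanishing at time $t$, and $\Lambda_Y=\Lambda(0)$. In a parallel frame $\mathsf R$ is the Riemann curvature operator. By Lemma \ref{jacobi}(1), $(\mathbf B)$ is therefore equivalent to scalar flag curvature. The propagator is an elliptic Fourier integral operator, so both directions of Theorem \ref{T1} apply to it. The Riemannian statement follows from Schur's lemma.
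\end{proof}

\begin{remark}
For $n\ge3$ there is no $p>2$ at which \eqref{SF} holds on all Riemannian manifolds. Indeed, choose an integer $k\ge3$ with $k\gamma>1$. Choose a metric with $\mathsf R(t)=t^{k-3}\mathsf R_0$ along one geodesic, where $\mathsf R_0$ is symmetric and not scalar. Take a basis $e,\mathsf R_0e,e_3,\dots,e_m$ and the initial data $(e,0),(0,e),(e_3,0),\dots,(e_m,0)$. The singular values are then comparable to $1,\dots,1,|t|^k$. If $Kb^k=b^{1/2}$, the ratio of \eqref{lb} to \eqref{ub} is at least a constant times $b^{1/(2k)-\gamma/2}$, which is a positive power of $K$.
\end{remark}

\end{document}
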